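\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\bA}{{\mathbf{A}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bN}{{\mathbf{N}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bZ}{{\mathbf{Z}}}
\newcommand{\tbG}{{\tilde\bG}}
\newcommand{\tbK}{{\tilde\bK}}
\newcommand{\tbL}{{\tilde\bL}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\ad}{{\operatorname{ad}}}
\newcommand{\Br}{{\operatorname{Br}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
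\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\sR}{{{}^*\!R}}
\newcommand{\RLG}{{R_\bL^\bG}}
\newcommand{\RKG}{{R_\bK^\bG}}
\newcommand{\RMG}{{R_\bM^\bG}}
\newcommand{\sRMG}{{\sR_\bM^\bG}}
\newcommand{\Zc}{{Z^\circ}}
\let\eps=\epsilon
\let\la=\lambda
\let\ka=\kappa
\let\om=\omega
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Lusztig restriction and $\ell$-blocks]{Lusztig restriction and $\ell$-blocks\\ of arbitrary finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We parametrise the $\ell$-blocks of an arbitrary finite reductive group
bijectively, for every non-defining prime $\ell$ including $\ell=2$. We also
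show that Lusztig induction from an $e$-split Levi subgroup sends all
characters of a block into a single block, which can be read off from the
block idempotents.
\end{abstract}

\maketitle

\section{Introduction}

The $\ell$-blocks of a finite reductive group $\bG^F$ in non-defining
characteristic are closely tied to Lusztig induction from $e$-split Levi
subgroups. This was shown for unipotent blocks by Brou\'e--Malle--Michel
\cite{BMM}, Cabanes--Enguehard \cite{CE94} and Enguehard \cite{En00}, and for
general blocks at good primes, with small exceptions, by Cabanes--Enguehard
\cite{CE99}. Building on \cite{BR03,KM13}, Kessar and Malle \cite[Thm.~A]{KM15}
treated all primes when $\bG$ is a Levi subgroup of a simple simply connected
group. They map the classes of $e$-Jordan quasi-central cuspidal pairs onto the
set of blocks. Their map is bijective for odd $\ell$, but not in general for
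$\ell=2$.

Later, Kessar and Malle \cite{KM23} considered Levi subgroups of groups with
connected centre and simple simply connected derived subgroup. There they
distributed all characters into blocks, up to some ambiguities in type $E_8$.
Rossi \cite{Ro24} proved, under hypotheses which force $\ell$ to be odd and
good, that Lusztig induction from $e$-split Levi subgroups respects blocks on
all characters. The $2$-blocks of special linear and unitary groups were
counted by Feng--Li--Zhang \cite{FLZ}.

In this paper we drop all assumptions on $\bG$, obtain a bijection also for
$\ell=2$, and allow arbitrary characters. Let $e=e_\ell(q)$ be the order of $q$
modulo~$\ell$ (modulo~$4$ if $\ell=2$), and let $E$ be the set of $d\ge1$ such
that $\ell$ divides $\Phi_d(q)$. We call a block \emph{$e$-cuspidal} if all its
irreducible characters are $e$-cuspidal. We call $(\bK,\ka)$ an
\emph{$\ell$-central pair} of $\bG$ if $\bK$ is an $E$-split Levi subgroup and
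$\ka\in\cE(\bK^F,s)$ for an $\ell'$-element $s$, such that
$$\ka(1)_\ell=|\bK^F:\Zc(\bK)^F|_\ell\quad\text{and}\quad
  C^\circ_{\bL^*}(s)\le\bK^*,\qquad\text{where }\bL=C_\bG(\Zc(\bK)_e).$$
We refer to $\bL$ as the \emph{hull} of $\bK$.

\begin{thmA}
 Let $\bG$ be any connected reductive group, $F$ a Frobenius endomorphism
 defining an $\FF_q$-structure on $\bG$, and $\ell$ a prime not dividing $q$.
 \begin{enumerate}[\rm(a)]
  \item For every $e$-split Levi subgroup $\bL$ and every $\ell$-block $c$ of
   $\bL^F$, a unique $\ell$-block $\RLG(c)$ of $\bG^F$ contains the
   constituents of $\RLG(\la)$ for all $\la\in\Irr(c)$.
  \item The map $(\bL,c)\mapsto\RLG(c)$ is a bijection from the
   $\bG^F$-classes of such pairs with $c$ $e$-cuspidal to the $\ell$-blocks of
   $\bG^F$. For such a pair, $\RLG(c)$ has a defect group
   $D\le N_{\bG^F}(\bL,c)$ such that $D\cap\bL^F$ is a defect group of $c$ and
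   $D\bL^F/\bL^F$ is a Sylow $\ell$-subgroup of $N_{\bG^F}(\bL,c)/\bL^F$.
  \item For every $\ell$-central pair $(\bK,\ka)$ the constituents of
   $\RKG(\ka)$ lie in one $\ell$-block. This defines a bijection from the
   $\bG^F$-classes of $\ell$-central pairs to the $\ell$-blocks of $\bG^F$.
  \item Let $\Xi(\bL,\la)$ be the block containing the constituents of
   $\RLG(\la)$. Then $\Xi$ maps the $\bG^F$-classes of $e$-Jordan
   quasi-central cuspidal pairs onto the $\ell$-blocks of $\bG^F$. The fibre
   over the block labelled by $(\bK,\ka)$ consists of the classes of the
   $(\bL,\la)$ with $\bL$ the hull of $\bK$ and $\la$ a constituent of
   $R_\bK^\bL(\ka)$. This map is bijective if $\ell$ is odd, and also if
   $\ell=2$ and $Z(\bG)/\Zc(\bG)$ is a $2$-group.
  \item If $\ell$ is odd and good for $\bG$, and $\ell\ne3$ when $\bG^F$ has a
   factor of type ${}^3\!D_4$, then $\Xi$ is bijective on the classes of all
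   $e$-Jordan-cuspidal pairs $(\bL,\la)$ with $\la\in\cE(\bL^F,\ell')$.
 \end{enumerate}
\end{thmA}

Part (a) follows from an explicit formula. For an element $a=\sum a_gg$ of a
group algebra and a subgroup $Y$, let $a_Y:=\sum_{g\in Y}a_gg$ be the
\emph{truncation} of $a$ to $Y$. We write $a_\bM$ for $a_{\bM^F}$.

\begin{thmB}
 In the setting of Theorem~A, let $b$ be a block idempotent of $\bG^F$ in
 characteristic $\ell$ and let $\bM$ be an $e$-split Levi subgroup. Then $b_\bM$
 is a (possibly empty) sum of block idempotents of $\bM^F$, and
 $$\sRMG(b\cdot f)=b_\bM\cdot\sRMG(f)\qquad
   \text{for all class functions $f$ on $\bG^F$.}$$
\end{thmB}

Thus truncation behaves like a Brauer morphism even when $\bM$ is not the
connected centraliser of an $\ell$-subgroup. Theorem~B and parts (a), (b) of
Theorem~A are proved without any previous classification of blocks. For
(c)--(e) we use \cite[Thm.~A]{KM15} for simple simply connected groups, and one
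lemma from \cite{KM23}. Our arguments for (b) pass to centralisers and those for
Theorem~B change the centre, so it matters that no condition is placed on $\bG$.

We use the Mackey formula for Lusztig induction, which implies independence of
the parabolic subgroup. For $q>2$ it is a theorem of Bonnaf\'e--Michel
\cite{BM11}. The cases they left open for $q=2$ are settled in the preprint
\cite{Co} of Cotner.

Comparing Lusztig restriction with Brauer morphisms through generalised
decomposition maps is an idea of Brou\'e--Michel \cite{BrMi}. Working with
connected centralisers comes from \cite[\S2]{CE99}. For good primes, the pairs
$(\bL,c)$ were studied in \cite{CE99} and by Rossi \cite{Ro23}.

Section~\ref{sec:trunc} develops truncation of block idempotents. Theorem~B is
proved in Section~\ref{sec:main}; the hard case is that of class functions
supported on elements with central $\ell$-part. Section~\ref{sec:conj} contains
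a Sylow-type conjugacy theorem for the pairs $(\bL,c)$. In
Section~\ref{sec:param} we determine the $e$-cuspidal blocks and deduce
Theorem~A.

\section{Block idempotents and Levi subgroups}   \label{sec:trunc}

Throughout, $\bG,F,q,\ell,e,E$ are as above and $p$ is the prime dividing $q$.
Inductions on $\bG$ are on $\dim[\bG,\bG]$.

\subsection{Notation and quoted results}
Class functions take values in $\overline\QQ_\ell$, whose valuation ring $\cO$
has maximal ideal $\fp$ and residue field $k$. For a finite group $X$ we identify
central idempotents of $kX$ with their lifts to $\cO X$; blocks are the
primitive ones. We write $b\le b'$ if $bb'=b$, and $b\cdot f$ for the projection
of a class function $f$ to the span of $\Irr(b)$.

An $E$-torus is an $F$-stable torus whose order polynomial is a product of
$\Phi_d$ with $d\in E$, and $E$-split Levi subgroups are centralisers of
$E$-tori. The largest $E$-subtorus $\bT_E$ of an $F$-stable torus $\bT$
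satisfies $|\bT^F|_\ell=|\bT_E^F|_\ell$. Hence
\begin{equation}   \label{eq:centre}
 |\Zc(\bK)^F|_\ell>|\Zc(\bG)^F|_\ell\quad\text{for every proper $E$-split Levi
 subgroup $\bK$.}
\end{equation}
Lusztig series are rational, and the elements of $\cE(\bG^F,\ell')$ are called
\emph{$\ell'$-characters}. They are trivial on $Z(\bG)^F_\ell$. For an
$F$-stable Levi subgroup $\bL$ and semisimple $x\in\bL^{*F}$ we use the
following.
\begin{enumerate}[(L1)]
 \item $\RLG$ maps $\cE(\bL^F,x)$ into $\ZZ\cE(\bG^F,x)$ and multiplies degrees
  by $\pm|\bG^F:\bL^F|_{p'}$. If $C_{\bG^*}(x)\le\bL^*$, then $\pm\RLG$ is a
  bijection between these series \cite[15.7, 8.27]{CE04}. If moreover $x$ is an
  $\ell'$-element, it is a block preserving bijection
  $\cE_\ell(\bL^F,x)\to\cE_\ell(\bG^F,x)$ \cite{BR03}.
 \item Every block contains an $\ell'$-character \cite[9.12]{CE04}.
 \item Lusztig induction and restriction commute with induction and restriction
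  along connected subgroups containing $[\bG,\bG]$ \cite[10.10]{B06}, and with
  inflation along quotients by central tori \cite[13.22]{DM91}.
 \item Let $\bG\le\tbG$ be a regular embedding and $\tilde x\in\tbG^{*F}$ a lift
  of $x$. Characters in $\cE(\tbG^F,\tilde x)$ restrict to $\bG^F$ without
  multiplicities, and their constituents form $\cE(\bG^F,x)$
  \cite[15.6, 15.11]{CE04}.
\end{enumerate}

\subsection{Brauer morphisms}
If an $\ell$-group $Q$ acts on $X$, then $\Br_Q$ is truncation to $C_X(Q)$. It
is multiplicative on $Q$-stable elements. For a block $b$ of $X$ with defect
group $D$ put $\delta(b):=|X:D|_\ell$. The next two lemmas are standard.

\begin{lem}   \label{lem:delta}
 Let a finite group $A$ act on $X$, inducing all inner automorphisms and fixing
 the block $b$. The maximal $\ell$-subgroups $P\le A$ with $\Br_P(b)\ne0$ are
 conjugate, and $|A:P|_\ell=\delta(b)$.
\end{lem}

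\begin{proof}
They are the defect groups of the primitive idempotent $b$ of $(kX)^A$, hence
conjugate. So $|A:P|_\ell$ is the least $\ell$-part of the length of an
$A$-orbit in the support of $b$, and this is at least $\delta(b)$. Write
$b=\sum_Ca_C\hat C$ in terms of class sums and let $\om_b$ be the central
character of $b$. Since $1=\sum_Ca_C\om_b(\hat C)$, some class $C$ with
$a_C\om_b(\hat C)\ne0$ has an $A$-orbit of length prime to $\ell$. Such a $C$ is
a defect class, so $|C|_\ell=\delta(b)$.
\end{proof}

\begin{lem}   \label{lem:conn}
 Let $Q$ be a finite abelian $\ell$-group of automorphisms of $\bG$ commuting
 with $F$, and $\bC:=C_\bG^\circ(Q)$. Then $\bC$ is reductive, $C_\bG(Q)/\bC$ is
 an $\ell$-group, and $\Br_Q(b)=b_\bC$ for every $Q$-stable central idempotent
 $b$ of $k\bG^F$.
\end{lem}

\begin{proof}
For the first two claims we may assume that $Q$ is cyclic. Consider the isogeny
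$\bG_{\rm sc}\times\Zc(\bG)\to\bG$, with kernel $Z$. The fixed points of $Q$ in
$\bG_{\rm sc}$ are connected reductive \cite[8.1]{St}. Those in $\Zc(\bG)$ have
a component group killed by $|Q|$, by the norm map. The cokernel of the induced
map on fixed points embeds in the $\ell$-group $H^1(Q,Z)$. This proves the two
claims. The last one follows because $b$ is supported on $\ell$-regular
elements.
\end{proof}

Let $x\in\bG^F$ be an $\ell$-element and $\bC=C^\circ_\bG(x)$. For a class
function $f$ on $\bG^F$ define $d^xf$ on $\bC^F$ by $y\mapsto f(xy)$ for
$\ell$-regular $y$, and by zero elsewhere. By Lemma~\ref{lem:conn} the $d^xf$
determine $f$. Brauer's second main theorem and \cite[21.4]{CE04} give
\begin{equation}   \label{eq:dx}
 d^x(b\cdot f)=b_\bC\cdot d^xf,\qquad
 d^x\circ\sR_\bL^\bG=\sR_{C^\circ_\bL(x)}^{\bC}\circ d^x\quad(x\in\bL^F).
\end{equation}

\subsection{Diagonal automorphisms}   \label{subsec:diag}
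Put $\cZ(\bG):=Z(\bG)/\Zc(\bG)$, fix a regular embedding $\bG\le\tbG$, and let
$$\Gamma:=\tbG^F/\bG^FZ(\tbG)^F\cong\cZ(\bG)/(F-1)\cZ(\bG).$$
For an $F$-stable Levi subgroup $\bL$ and $\tbL:=\bL Z(\tbG)$ we have
$\Gamma=\tbL^F/\bL^FZ(\tbG)^F$. So $\Gamma$ acts on the class functions of
$\bL^F$, compatibly with Lusztig induction, restriction and series.

\begin{lem}   \label{lem:stable}
 $\Gamma_\ell$ fixes every $\ell'$-character and every block of $\bL^F$.
\end{lem}

\begin{proof}
An $\ell'$-character $\la$ lies under some $\tilde\la\in\cE(\tbL^F,\tilde s)$
with $\tilde s$ an $\ell'$-element. By (L4) the length of the orbit of $\la$ is
the number of linear characters of $\tbL^F/\bL^F$ fixing $\tilde\la$. These
correspond to central elements $z$ with $\tilde sz$ conjugate to $\tilde s$, so
they form an $\ell'$-group. For blocks use (L2).
\end{proof}

We shall enlarge $\bG$ as follows. Given an $F$-stable subgroup
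$N\le\cZ(\bG)_\ell$, choose a finite $F$-stable $\ell$-subgroup
$Z_0\le Z(\bG)$ with image $N$, and an $F$-stable maximal torus $\bT$. Set
$$\bG_N:=(\bG\times\bT)/\{(z,z^{-1})\mid z\in Z_0\}.$$
This group contains $\bG$, has the same derived subgroup, and
$\cZ(\bG_N)=\cZ(\bG)/N$. Its rational points act on $\bG^F$ through the image of
$N$ in $\Gamma_\ell$. By Lemma~\ref{lem:stable}, central idempotents of
$k\bG^F$ stay central in $k\bG_N^F$, and likewise for Levi subgroups. Extension
by zero of $\bG_N^F$-invariant class functions is a multiple of induction.
Hence it commutes with these idempotents and, by (L3), with Lusztig restriction.

\subsection{Truncation}
Part (b) below is modelled on the classical result on induced characters
\cite[Cor.~6.4]{Na}.

\begin{prop}   \label{prop:trunc}
 Let $\bK$ be an $E$-split Levi subgroup of $\bG$.
 \begin{enumerate}[\rm(a)]
  \item The map $b\mapsto b_\bK$ sends central idempotents of $k\bG^F$ to
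   central idempotents (possibly zero) of $k\bK^F$ and preserves products.
  \item If $\ka\in\Irr(b_\bK)$, then $\RKG(\ka)$ has a constituent in
   $\Irr(b)$. In particular, if $\RKG(\ka)=\pm\chi$ with $\chi$ irreducible,
   then $\chi\in\Irr(b)$ if and only if $\ka\in\Irr(b_\bK)$.
 \end{enumerate}
\end{prop}

\begin{proof}
Let $\beta$ be the coefficient function of $b\in\cO\bG^F$. We prove (a) by
induction, together with the congruence
\begin{equation}   \label{eq:cong}
 \sR_\bK^\bG(\beta)\equiv\beta|_{\bK^F}\pmod\fp.
\end{equation}
We may assume $\bK\ne\bG$. Passing to $\bG_N$ with $N=\cZ(\bG)_\ell$, we may
also assume that $\cZ(\bG)$ is an $\ell'$-group. By \eqref{eq:centre} there is
$z\in Z(\bK)^F_\ell$ not central in $\bG$. Then $\bK$ is $E$-split in
$\bC:=C^\circ_\bG(z)$ and $b_\bK=(b_\bC)_\bK$. So (a) follows from
Lemma~\ref{lem:conn} and induction.

Let $f$ be an $\cO$-valued class function supported on $\ell$-regular elements,
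and put $f'(g):=f(g_{\ell'})$. By Brauer's characterisation of characters,
$f'\in\cO\,\Irr(\bG^F)$. Hence $\psi:=\sR_\bK^\bG(f')$ lies in
$\cO\,\Irr(\bK^F)$, and $\psi(zy)\equiv\psi(y)$ for all $y$. By \eqref{eq:dx},
$$\sR_\bK^\bG(f)=d^1\psi\equiv d^z\psi=\sR_\bK^\bC(f|_{\bC^F}).$$
This argument also shows that Lusztig restriction preserves integrality of
functions supported on $\ell$-regular elements, and so preserves congruences
between them. Now $\beta|_{\bC^F}$ is congruent to the coefficient function of
the lift of $b_\bC$. So \eqref{eq:cong} follows by induction.

For $\ka\in\Irr(b_\bK)$, \eqref{eq:cong} and the integrality of central
characters give
$$\ka(1)^{-1}\sum_{y\in\bK^F}\sR_\bK^\bG(\beta)(y)\,\ka(y)\equiv1\pmod\fp.$$
By adjunction $\sum_g\beta(g)\RKG(\ka)(g)\ne0$, which is the first claim of (b).
For the second, apply the first to $b$ and to $1-b$.
\end{proof}

\section{Lusztig induction and $\ell$-blocks}   \label{sec:main}

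In view of Proposition~\ref{prop:trunc}(a), Theorem~B is contained in the
following.

\begin{thm}   \label{thm:B}
 Let $\bM$ be an $e$-split Levi subgroup of $\bG$ and $b$ a central idempotent
 of $k\bG^F$. Then $\sRMG(b\cdot f)=b_\bM\cdot\sRMG(f)$ for all class functions
 $f$.
\end{thm}

The proof takes up this section. Choose a counterexample with $\dim[\bG,\bG]$
minimal. Then $\bM\ne\bG$. Replacing $b$ by $1-b$ if necessary, there is a
central idempotent $c$ of $k\bM^F$ with $cb_\bM=0$ such that
$\Delta(f):=c\cdot\sRMG(b\cdot f)$ is not always zero.

\subsection{Reductions}
The group $\bG$ is the quotient by a central torus of a group with simply
connected derived subgroup \cite[1.7.13]{GM20}. Central idempotents lift along
this quotient map, and truncation commutes with it. By (L3) we may therefore
assume that $[\bG,\bG]$ is simply connected. Then $Z(\bG^*)$ is connected.

By Lemma~\ref{lem:stable}, $\Delta$ is $\Gamma_\ell$-equivariant. So it is
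non-zero on the eigenspace $\cV$ of some character $\om$ of $\Gamma_\ell$. Pass
to $\bG_N$, where $N$ is the kernel of $\om$ on $\cZ(\bG)_\ell$. We may thus
assume that $\cZ(\bG)_\ell\cong\Gamma_\ell$ and that $\om$ is faithful.

Let $\bH:=[\tbG^*,\tbG^*]$. It is simply connected up to a bijective isogeny,
which we suppress. Let $\Lambda$ be the kernel of $\tbG^*\to\bG^*$, so that
$\Lambda\cap\bH\cong\Irr(\cZ(\bG))$. Viewed as a linear character of $\tbG^F$,
$\om$ corresponds to an element of $(\Lambda\cap\bH)^F$, which we also call
$\om$. By the previous paragraph,
\begin{equation}   \label{eq:omega}
 (\Lambda\cap\bH)_\ell=\langle\om\rangle.
\end{equation}

Choose an $F$-stable Levi subgroup $\bL\le\bM$, minimal such that
$\Theta:=\sR_\bL^\bM\circ\Delta$ is non-zero on $\cV$. We say that a class
function \emph{meets} a Lusztig series if it has a non-zero component in it. Let
$\Sigma\ne\emptyset$ be the set of semisimple $x\in\bL^{*F}$ such that some
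element of $\Theta(\cV)$ meets $\cE(\bL^F,x)$.

\begin{lem}   \label{lem:Sigma}
 Let $x\in\Sigma$.
 \begin{enumerate}[\rm(a)]
  \item Every $\Theta(f)$ vanishes at all $y\in\bL^F$ with $y_\ell\notin Z(\bG)$.
  \item $x\theta\in\Sigma$ for all $\theta\in Z(\bL^*)^F_\ell$.
  \item $C_{\bL^*}(x)$ lies in no proper $F$-stable Levi subgroup of $\bL^*$.
  \item $C_{\bG^*}(x_\ell)$ centralises no non-central $E$-torus of $\bG^*$.
 \end{enumerate}
\end{lem}

\begin{proof}
(a) Let $u\in\bM^F$ be an $\ell$-element not central in $\bG$. Then
$\bM':=C^\circ_\bM(u)$ is $e$-split in $\bC:=C^\circ_\bG(u)$, and the theorem
holds for $\bC$. By \eqref{eq:dx},
$$d^u\Delta(f)=c_{\bM'}\cdot\sR_{\bM'}^\bC(b_\bC\cdot d^uf)
  =(cb_\bM)_{\bM'}\cdot\sR_{\bM'}^\bC(d^uf)=0.$$
Now apply \eqref{eq:dx} to $\sR_\bL^\bM$.

(b) Let $\hat\theta$ be the linear character of $\bL^F$ attached to $\theta$.
Define $h$ on $\bG^F$ by $h(g)=\hat\theta(g_\ell)$ if $g_\ell\in Z(\bG)$, and
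$h(g)=0$ otherwise. Multiplication by $h$ preserves $\cV$, and
$d^u(hf)=h(u)d^uf$. So \eqref{eq:dx} and (a) give
$\Theta(hf)=\hat\theta\,\Theta(f)$.

(c) Otherwise, by (L1), all of $\cE(\bL^F,x)$ is Lusztig induced from a proper
Levi subgroup. It is then orthogonal to $\Theta(\cV)$, by minimality of $\bL$.

(d) We argue as in the first step of the proof of \cite[Thm.~3.4]{KM15}. Since
$x\in\Sigma$, there is $\mu\in\Irr(c)$ such that $\RMG(\mu)$ has a constituent
$\chi\in\Irr(b)$, with $\mu\in\cE(\bM^F,x)$. Suppose that $C_{\bG^*}(x_\ell)$
centralises a non-central $E$-torus, and let $\bK^*$ be the centraliser of this
torus. An $F$-stable maximal torus of $\bM^*$ containing $x$ lies in $\bK^*$.
Dualising with respect to it gives a proper $E$-split Levi subgroup $\bK$ of
$\bG$ such that $\bM_1:=\bM\cap\bK$ is $e$-split in $\bK$ and $E$-split in
$\bM$.

We have $C_{\bG^*}(x)\le\bK^*$ and $C_{\bM^*}(x)\le\bM_1^*$. By (L1) and
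transitivity, $\mu=\pm R_{\bM_1}^\bM(\mu_1)$ with $\mu_1\in\cE(\bM_1^F,x)$, and
$\chi=\pm\RKG(\ka)$ for a constituent $\ka$ of $R_{\bM_1}^\bK(\mu_1)$.
Proposition~\ref{prop:trunc}(b) gives $\ka\in\Irr(b_\bK)$. The theorem for $\bK$
gives $\mu_1\in\Irr(b_{\bM_1})$. Then Proposition~\ref{prop:trunc}(b) gives
$\mu\in\Irr(b_\bM)$, contradicting $cb_\bM=0$.
\end{proof}

\subsection{Semisimple labels}
Fix $x\in\Sigma$. Choose $f\in\cV$ in the span of $\cE(\bG^F,x)$ such that
$\vhi:=\Theta(f)$ meets $\cE(\bL^F,x)$. By (L1), the labels of all series met by
$\vhi$ are $\bG^{*F}$-conjugate to $x$.

Lift $x$ to $\tilde x\in\tbL^{*F}$ and write $\tilde x_\ell=tz_0$ with
$\ell$-elements $t\in\bH$ and $z_0\in\Zc(\tbG^*)$. Consider the
$\tbG^{*F}$-conjugates $\tilde x'\in\tbL^*$ of $\tilde x$ whose image $x'$ labels
a series met by $\vhi$. Every series met by $\vhi$ arises in this way. Write
$\tilde x'_\ell=t'z_0$, and let $\cT$ be the set of all these $t'$. It consists
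of $\bH$-conjugates of $t$ lying in the Levi subgroup $\bN:=\tbL^*\cap\bH$. Let
$\bA$ be the torus $\bN/[\bN,\bN]$.

\begin{lem}   \label{lem:T}
 Let $t'\in\cT$.
 \begin{enumerate}[\rm(a)]
  \item $t'\om$ is $\bN$-conjugate to $t'$.
  \item $t'\theta$ is $\bH$-conjugate to $t$ for all $\theta\in Z(\bN)^F_\ell$.
  \item The image of $\cT t^{-1}$ in $\bA$ is $\bA^F_\ell$.
 \end{enumerate}
\end{lem}

\begin{proof}
(a) The $\om$-eigenfunction $\vhi$ involves some $\la\in\cE(\bL^F,x')$, so $\om$
is trivial on the inertia group of $\la$ in $\tbL^F$. A character
$\tilde\la\in\cE(\tbL^F,\tilde x')$ above $\la$ is induced from that inertia
group. Hence $\om\tilde\la=\tilde\la$, and $\tilde x'\om$ is $\tbL^*$-conjugate
to $\tilde x'$. Take $\ell$-parts.

(b) As $\theta\in\bH$, the linear character $\hat\theta$ of $\tbL^F$ is trivial
on $Z(\tbG)^F$. By Lemma~\ref{lem:Sigma}(a), $\hat\theta\vhi=\vhi$. So
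$\tilde x'\theta$ is conjugate to $\tilde xz$ for some $z\in\Lambda$, and
$z\in\bH$ by comparison modulo $\bH$. Take $\ell$-parts and use
\eqref{eq:omega} and (a).

(c) The group $Z(\tbL)^F_\ell$ fixes $\vhi$ and $\om$ is faithful. Therefore
$$Z(\tbL)^F_\ell=Z(\bL)^F_\ell\,Z(\tbG)^F_\ell.$$
The characters in $\cE(\tbL^F,\tilde x')$ have a common central character
$\eta'$ on this group. It corresponds by duality to the image of
$\tilde x'_\ell$ in $\tbL^*/[\tbL^*,\tbL^*]$. Its restriction $\eta$ to
$Z(\tbG)^F_\ell$ does not depend on $\tilde x'$.

Pick $y$ with $\vhi(y)\ne0$. By Lemma~\ref{lem:Sigma}(a), the function
$z\mapsto\vhi(zy)$ on $Z(\bL)^F_\ell$ is a non-zero multiple of $\eta$ on
$Z(\bG)^F_\ell$, and vanishes elsewhere. So it involves every extension of
$\eta|_{Z(\bG)^F_\ell}$ to $Z(\bL)^F_\ell$. Hence every extension of $\eta$ to
$Z(\tbL)^F_\ell$ occurs as some $\eta'$. As $\bA$ is dual to $Z(\tbL)/Z(\tbG)$,
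this is (c).
\end{proof}

Since $\bL\le\bM\ne\bG$, we have $\Zc(\bN)_e\ne1$. So there is a product $\bH_1$
of an $F$-orbit of simple factors of $\bH$ such that
$$\bS:=\Zc(\bN_1)_e\ne1,\qquad\text{where }\bN_1:=\bN\cap\bH_1.$$
Note that $\bH_1$ does not depend on $x$. The index $1$ will denote projection
to $\bH_1$. Then $(\bA_1)^F_\ell\ne1$, and $\bN_1$ is proper in each simple
factor of $\bH_1$. As $F(\om)=\om$, the components of $\om_1$ in these factors
all have the same order $d$.

Put $n:=\ell$ for odd $\ell$, and $n:=4$ for $\ell=2$. The next proof uses the
description of centralisers by the fundamental alcove, as in \cite{B05}.

\begin{lem}   \label{lem:order}
 If $\bH_1$ is of type $A$, then $t_1^d$ is central. If it is not of type $A$
 and $\ell\le3$, then $t_1^n$ is central. If $\ell=2$, and $\bH_1$ is of type
 $B_r$, or of type $D_r$ with $r$ odd and $d\le2$, then $t_1^2$ is central.
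\end{lem}

\begin{proof}
Let bars denote images in $\bH_\ad$. By \eqref{eq:omega}, $C_{\bG^*}(x_\ell)$
has the same image in $\bH_\ad$ as
$\{g\in\bH\mid gtg^{-1}\in t\langle\om\rangle\}$. Let $\bZ$ be the largest
central torus of this image. By Lemma~\ref{lem:Sigma}(d), $\bZ^F_\ell=1$.

Represent the class of $t$ by a point $v$ of the closed fundamental alcove of
$\bH$, on which $Z(\bH)$ acts by diagram automorphisms. By
Lemma~\ref{lem:T}(a), $\om$ fixes $v$. Let $V$ be the affine subspace fixed by
$\om$ and by the reflections in the walls containing $v$. Its direction is the
cocharacter space of $\bZ$. Both $V$ and $\bZ$ are products over the simple
factors of $\bH$.

Fix a simple factor of $\bH_1$. Let $O$ be an $\om$-orbit of vertices of the face
whose interior contains the corresponding component of $v$. Let $m$ be their
common coefficient in the highest root, with $m=1$ for the vertex $0$. The
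barycentre of $O$ lies in the corresponding factor of $V$, and $|O|m$ times it
is a coweight. So in this simple factor the order $a$ of $\bar t$ modulo $\bZ$
divides $|O|m$. As $\bar t$ is $F$-fixed, $a$ is the same for all factors of
$\bH_1$. Thus $\bar t_1^{\,a}\in\bZ^F_\ell=1$, and the order of $\bar t_1$
divides $(|O|m)_\ell$.

In type $A$ we have $|O|m=d$. The other extended Dynkin diagrams show that
$|O|m$ divides $2$ in type $B_r$, and in type $D_r$ with $r$ odd and $d\le2$.
It divides $4$ in the remaining classical cases, and it is at most $6$ in the
exceptional types.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
We reach a contradiction in each of three cases.

\smallskip
\emph{Case 1: $d=1$ and $\ell$ is good for $\bN_1$.}
Here $C_{\bN_1}(t_1)$ is connected \cite[8.1]{St}, hence a Levi subgroup of
$\bN_1$ \cite[13.16]{CE04}. It is $F$-stable because $F(t)\in tZ(\bH)$. By
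\eqref{eq:omega} and $\om_1=1$, the preimage of $C_{\bL^*}(x)$ in $\tbL^*$
centralises $t_1$. So Lemma~\ref{lem:Sigma}(c) forces $t_1\in Z(\bN_1)$.

Since $Z(\bG^*)$ is connected, $\bar t_1^{-1}$ lifts to some
$\theta\in Z(\bL^*)^F_\ell$. By Lemma~\ref{lem:Sigma}(b) we may replace $x$ by
$x\theta$, and then $t_1$ is central in $\bH_1$. Now $\cT_1=\{t_1\}$, which
contradicts Lemma~\ref{lem:T}(c).

\smallskip
\emph{Case 2: $\bH_1$ is of type $A$.}
Work in a simple factor $\SL_r$. By Lemma~\ref{lem:order} the eigenvalues of $t$
lie in one coset of the group of $d$-th roots of unity. By
Lemma~\ref{lem:T}(a), on each diagonal block of $\bN_1$, any $t'\in\cT$ has all
elements of this coset as eigenvalues, with equal multiplicities. So the
determinants of the blocks do not depend on $t'$. This again contradicts
Lemma~\ref{lem:T}(c).

\smallskip
\emph{Case 3: all other cases.}
As $\bN_1$ is proper in each simple factor, Case~1 covers $\ell\ge5$ outside
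type $A$. It also covers $\ell=3$, except for $E_7$, $E_8$, and $E_6$ with
$d=3$. So we have one of these, or $\ell=2$. In particular $e\le2$, and
$t_1^n$ is central by Lemma~\ref{lem:order}.

Let $\bT$ be an $F$-stable maximal torus of $\bN_1$. Its cocharacter lattice $Y$
is the coroot lattice of $\bH_1$. Let $\exp$ identify $Y[1/\ell]/Y$ with the
group of $\ell$-elements of $\bT$. On $Y(\bS)$ the map $F$ acts as $\eps q$,
where $\eps=\pm1$ and $\eps q\equiv1\pmod n$. Fix a primitive $\mu\in Y(\bS)$.
Then $\theta:=\exp(\mu/n)$ lies in $Z(\bN_1)^F$ and has order~$n$.

Let $(\,,\,)$ be the form invariant under the Weyl group for which
$Q(y):=(y,y)/2$ equals $1$ on the short coroots of each simple factor. As
$(\alpha^\vee,y)=Q(\alpha^\vee)\alpha(y)$, coweights pair integrally with $Y$.
So for a coweight $\nu\in Y[1/\ell]$, the coset $Q(\nu)+n\ZZ$ depends only on
the conjugacy class of $\exp(\nu/n)$.

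Each $t_1'\in\cT_1$ is $\bN_1$-conjugate to $\exp(\nu/n)$ for such a coweight
$\nu$. By Lemma~\ref{lem:T}(b), $Q(\nu+\mu)-Q(\nu)\in n\ZZ$. That is,
$$(\nu,\mu)\equiv-Q(\mu)\pmod n.$$
The character $\xi:=(\mu,\cdot\,)$ of $\bT$ is orthogonal to the coroots of
$\bN_1$, so it is a character of $\bA_1$. By the congruence it is constant on
$\cT_1$. Lemma~\ref{lem:T}(c) now shows that $\xi$ is trivial on
$(\bA_1)^F_\ell$. Hence $a\xi\in(F-1)X(\bA_1)$ for some $a$ prime to $\ell$.

The map $q^{-1}F$ preserves the form, so $F\xi=\eps q\xi$. As $F-1$ is
injective, $a\xi\in(\eps q-1)X(\bA_1)$. Therefore
$$\xi/n\in X(\bA_1).$$
In particular $\mu/n$ lies in the dual lattice $Y^\#$ of $Y$, and it has order
$n$ in $Y^\#/Y$.

For a simple factor, $Y^\#/Y$ has exponent $1$ in type $E_8$, and exponent $3$ in
types $G_2$ and $E_6$. It has exponent $4$ in types $B_r$ and $D_r$ with $r$
odd, and exponent $2$ in the other types different from $A$. This leaves two
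possibilities.
\begin{itemize}
 \item We have $\ell=2$, and type $B_r$, or type $D_r$ with $r$ odd and $d\le2$.
  Then $t_1^2$ is central by Lemma~\ref{lem:order}. As $t_1\theta$ is conjugate
  to $t_1$, we get $t_1^2\theta^2=t_1^2$. But $\theta$ has order $4$.
 \item We have type $D_r$ with $r$ odd and $d=4$, or type $E_6$ with $d=3$. Then
  the components of $\om_1$ generate $Z(\bH_1)$. They lie in $[\bN_1,\bN_1]$ by
  Lemma~\ref{lem:T}(a). So $\xi/n$ is trivial on $Z(\bH_1)$ and lies in the root
  lattice, which the form identifies with $Y$. Thus $\mu/n\in Y$, although $\mu$
  is primitive.
\end{itemize}
Both are impossible, and the theorem is proved.\qed

\section{Conjugacy of cuspidal blocks}   \label{sec:conj}

Let $\bK$ be an $E$-split Levi subgroup and $c$ a block of $\bK^F$. By
Proposition~\ref{prop:trunc}(a) there is a unique block $b$ of $\bG^F$ with
$c\le b_\bK$. We say that $(\bK,c)$ lies \emph{under} $b$. A pair $(\bL,c)$ is
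\emph{minimal} if $\bL$ is $e$-split and $c_\bM=0$ for all proper $e$-split Levi
subgroups $\bM$ of $\bL$. Every block $b$ has a minimal pair under it: take an
$e$-split $\bL$ minimal with $b_\bL\ne0$.

\subsection{Two tools}
Let $A$ be the preimage of $\Gamma_\ell$ in $\bG_\ad^F$. It contains all
$\ell$-elements of $\bG_\ad^F$. If $\bar\bK$ is the image of $\bK$ in $\bG_\ad$,
then $A$ is the product of $A\cap\bar\bK$ and the image of $\bG^F$. So by
Lemma~\ref{lem:stable}, the $A$-orbit of $(\bK,c)$ is its $\bG^F$-orbit.

We use Brauer pairs $(Q,\beta)$ of the $A$-algebra $k\bG^F$. Here $Q\le A$ is an
$\ell$-subgroup and $\beta$ is a block of $C_{\bG^F}(Q)$. By Brou\'e--Puig
\cite{BP}, a pair contains a unique pair for each subgroup of $Q$, a non-maximal
pair is normal in a larger one, and the maximal $b$-Brauer pairs are
$A$-conjugate. By Lemma~\ref{lem:delta}, a $b$-Brauer pair $(Q,\beta)$ is
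maximal exactly when $|A:Q|_\ell=\delta(b)$.

The second tool is a form of Minkowski's lemma.

\begin{lem}   \label{lem:Mink}
 An automorphism $\sigma$ of finite order of an $e$-torus $\bS$ which commutes
 with $F$ and fixes $\bS^F_\ell$ pointwise is trivial.
\end{lem}

\begin{proof}
On $Y=Y(\bS)$ we have $F=q\tau$ with $\Phi_e(\tau)=0$, and
$\bS^F\cong Y/(F-1)Y$. Since $e\mid\ell-1$ or $e\le2$, the lattice
$Y\otimes\ZZ_\ell$ is the direct sum of the eigenspaces of $\tau$. On one of
them, say $Y_1$, we have $F\equiv1\pmod n$, with $n$ as in
Section~\ref{sec:main}. So $\sigma$ is trivial on $Y_1/nY_1$, and hence on $Y_1$
by Minkowski's lemma. As $\sigma$ is defined over $\QQ$ and the eigenvalues of
$\tau$ are Galois conjugate, $\sigma=1$.
\end{proof}

\subsection{The conjugacy theorem}

\begin{thm}   \label{thm:conj}
 The minimal pairs $(\bL,c)$ under a block $b$ of $\bG^F$ are
 $\bG^F$-conjugate, and
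 $\delta(b)=|\bG^F:N_{\bG^F}(\bL,c)|_\ell\,\delta(c)$.
\end{thm}

\begin{proof}
We use induction. If $(\bG,b)$ is minimal there is nothing to prove, so let
$\bL\ne\bG$. Put $\bS:=\Zc(\bL)_e$ and $N:=N_A(\bL,c)$. Let $P\le N$ be a maximal
$\ell$-subgroup with $\Br_P(c)\ne0$, and $Z:=Z(P)$.

\emph{Step 1: passing to a centraliser.}
The normal $\ell$-subgroup $Z(\bar\bL)^F_\ell\ne1$ of $N$ acts trivially on
$\bL^F$, so it lies in $P$. Thus $Z\ne1$, and by Lemma~\ref{lem:Mink}, $Z$
centralises $Z(\bar\bL)_e$. Hence $Z\le\bar\bL$. So $\bC:=C^\circ_\bG(Z)$ contains
$\bS$ and has a smaller derived subgroup than $\bG$. The subgroup
$\bL_1:=C^\circ_\bL(Z)=C_\bC(\bS)$ is $e$-split in $\bC$.

By Lemma~\ref{lem:conn}, $\Br_P(c_{\bL_1})=\Br_P(c)\ne0$. So there is a
$P$-stable block $c_1\le c_{\bL_1}$ with $\Br_P(c_1)\ne0$. Let $b_1$ be the block
of $\bC^F$ above $(\bL_1,c_1)$. It is $P$-stable and $\Br_P(b_1)\ne0$. Moreover
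$b_1\le b_\bC$, because $(b_\bC)_{\bL_1}=(b_\bL)_{\bL_1}\ge c_1$.

Let $\bS'\ge\bS$ be an $e$-torus of $\bL_1$ such that $c_1$ has non-zero
truncation to $C_\bC(\bS')^F$. Then $c$ has non-zero truncation to
$C_\bL(\bS')^F$, so $\bS'=\bS$ by minimality. Hence $(\bL_1,c_1)$ is minimal in
$\bC$, and $\Zc(\bL_1)_e=\bS$. In particular, $(\bL_1,c_1)$ determines
$(\bL,c)$.

\emph{Step 2: $P$ is maximal for $b_1$.}
Put $A_1:=N_A(Z,b_1)$ and $N_1:=N_{A_1}(\bL_1,c_1)$. By Step~1, $P\le N_1\le N$.
Suppose that $R\le N_1$ is an $\ell$-subgroup containing $P$ with
$\Br_R(c_1)\ne0$. Then $\Br_R(c)=\Br_R(c_{\bL_1})\ne0$, so $R=P$. By
Lemma~\ref{lem:delta}, $|N_1:P|_\ell=\delta(c_1)$.

By induction the $A_1$-orbit of $(\bL_1,c_1)$ is its $\bC^F$-orbit, and
$$|A_1:P|_\ell=|\bC^F:N_{\bC^F}(\bL_1,c_1)|_\ell\,\delta(c_1)=\delta(b_1).$$
By Lemma~\ref{lem:delta} again, no $\ell$-subgroup $R\le A_1$ with
$\Br_R(b_1)\ne0$ has larger order than $P$.

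\emph{Step 3: $P$ is maximal for $b$.}
Let $\beta_Z$ be the sum of the $C_{\bG^F}(Z)$-conjugates of $b_1$. By
Lemma~\ref{lem:conn} it is a block of $C_{\bG^F}(Z)$. Choose a block
$\beta_P\le\Br_P(\beta_Z)$. Then $(1,b)\le(Z,\beta_Z)\le(P,\beta_P)$.

Suppose that $(P,\beta_P)$ is normal in a pair $(R,\beta_R)$ with $R>P$. Then $R$
normalises $Z$, fixes $\beta_Z$, and $\Br_R(\beta_Z)\ne0$. So $R$ fixes a
$C_{\bG^F}(Z)$-conjugate $b_1'$ of $b_1$ with $\Br_R(b_1')\ne0$. This contradicts
Step~2. Therefore $(P,\beta_P)$ is maximal, and
$$\delta(b)=|A:P|_\ell=|A:N|_\ell\,\delta(c)
  =|\bG^F:N_{\bG^F}(\bL,c)|_\ell\,\delta(c).$$

\emph{Step 4: conjugacy.}
Carry out the same construction for a second minimal pair $(\bL',c')$ under $b$.
After conjugating by $A$, we may assume $(P',\beta_{P'})=(P,\beta_P)$. Then
$Z'=Z$ and $\beta_{Z'}=\beta_Z$. After conjugating by $C_{\bG^F}(Z)$, we may
assume $b_1'=b_1$. By induction $(\bL_1,c_1)$ and $(\bL_1',c_1')$ are
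$\bC^F$-conjugate. By Step~1, so are $(\bL,c)$ and $(\bL',c')$.
\end{proof}

We need a simpler variant for $E$-split Levi subgroups.

\begin{prop}   \label{prop:conjE}
 Let $(\bK_i,c_i)$, $i=1,2$, lie under $b$, and suppose that both
 $\Zc(\bK_i)^F_\ell$ are defect groups of $b$. Then the two pairs are
 $\bG^F$-conjugate.
\end{prop}

\begin{proof}
By \eqref{eq:centre} we may assume that both $\bK_i$ are proper. Then
$P_i:=Z(\bar\bK_i)^F_\ell\ne1$, and
$|A:P_i|_\ell=|\bG^F:\Zc(\bK_i)^F|_\ell=\delta(b)$. Put
$\bC_i:=C^\circ_\bG(P_i)\ge\bK_i$, and let $b_i\le b_{\bC_i}$ be the block above
$(\bK_i,c_i)$. Together with the block of $C_{\bG^F}(P_i)$ covering $b_i$, the
group $P_i$ forms a maximal $b$-Brauer pair. As in Step~4 we may assume
$P_1=P_2$ and $b_1=b_2$.

The Brauer image of $b_1$ at $\Zc(\bK_i)^F_\ell$ is non-zero, since
$(b_1)_{\bK_i}\ne0$. For any $\ell$-subgroup $R\le\bC_1^F$, $\Br_R(b_1)\ne0$
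implies $\Br_R(b)\ne0$. So both $\Zc(\bK_i)^F_\ell$ are defect groups of $b_1$,
and induction applies to $\bC_1$.
\end{proof}

\section{Parametrising $\ell$-blocks}   \label{sec:param}

\subsection{Cuspidal blocks and Jordan-cuspidal characters}
By \cite[Prop.~1.10]{CE99}, $\chi\in\Irr(\bG^F)$ is $e$-Jordan-cuspidal if and
only if $\sR_\bT^\bG(\chi)=0$ for all $F$-stable maximal tori $\bT$ with
$\bT_e\not\le Z(\bG)$. This holds if $\chi$ is $e$-cuspidal.

\begin{lem}   \label{lem:cusp}
 For a block $b$ of $\bG^F$ the following are equivalent:
 \begin{enumerate}[\rm(i)]
  \item $(\bG,b)$ is minimal;
  \item $b$ is $e$-cuspidal;
  \item all $\ell'$-characters in $b$ are $e$-Jordan-cuspidal.
 \end{enumerate}
\end{lem}

\begin{proof}
Theorem~\ref{thm:B} shows that (i) implies (ii), and (ii) implies (iii). Assume
(iii), and let $\bM$ be a proper $e$-split Levi subgroup. By (L1), $\sRMG$ sends
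the regular character to a non-zero multiple of the regular character. Project
to $b$ and to the $\ell'$-series. By Theorem~\ref{thm:B},
$$\sum_{\chi\in\Irr(b)\cap\cE(\bG^F,\ell')}\chi(1)\,\sRMG(\chi)
  =\pm|\bG^F:\bM^F|_{p'}\sum_{\mu\in\Irr(b_\bM)\cap\cE(\bM^F,\ell')}\mu(1)\mu.$$
The left side is orthogonal to all uniform functions, and so to the regular
character. Thus it has degree $0$. By (L2), $b_\bM=0$.
\end{proof}

Let $\chi\in\cE(\bG^F,s)$ with $s$ an $\ell'$-element, and put
$\bC_s:=C^\circ_{\bG^*}(s)$. Let $\alpha$ be a unipotent character of $\bC_s^F$ in
the orbit corresponding to $\chi$ under Jordan decomposition. Then
\begin{equation}   \label{eq:deg}
 \chi(1)_\ell=\frac{|\bG^F|_\ell}{|\bC_s^F|_\ell}\,\alpha(1)_\ell
 \le\frac{|\bG^F|_\ell}{|\Zc(\bC_s)^F|_\ell}.
\end{equation}
By \cite[Def.~2.12]{KM15}, $\chi$ is \emph{$e$-Jordan quasi-central cuspidal} if
$\Zc(\bC_s)_e\le Z(\bG^*)$ and $\alpha$ is $e$-cuspidal of quasi-central
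$\ell$-defect. A unipotent character of quasi-central $\ell$-defect is
$e$-cuspidal and of central $\ell$-defect \cite[Lemma~2.5]{KM23}. Applying this
in a regular embedding of $\bC_s$, we see that the definition amounts to
\begin{equation}
 \Zc(\bC_s)_e\le Z(\bG^*)\text{, and equality holds in \eqref{eq:deg}.}
 \tag{QC}
\end{equation}

We shall pass between $\bG$ and either a connected $F$-stable subgroup containing
$[\bG,\bG]$, or a quotient by a central torus. Characters and blocks
\emph{correspond} if they are related by covering or by inflation, respectively.

\begin{lem}   \label{lem:transfer}
 For corresponding $\ell'$-characters, $e$-Jordan-cuspidality of one is
 equivalent to that of the other, and likewise for {\rm(QC)}. For corresponding
 blocks the same holds for $e$-cuspidality.
\end{lem}

\begin{proof}
The first claim is \cite[Lemma~2.3]{KM15} for subgroups, and follows from (L3)
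for quotients. The two sides of \eqref{eq:deg} do not change, by (L4) and
Lemma~\ref{lem:stable}, and neither does the first condition in (QC). Finally,
the blocks covering a given block differ by linear characters of $\ell'$-order
\cite[Lemma~2.2]{KM13}. So each $\ell'$-character in one of two corresponding
blocks corresponds to one in the other. Now use Lemma~\ref{lem:cusp}.
\end{proof}

\subsection{The $\ell'$-characters of a cuspidal block}

\begin{prop}   \label{prop:central}
 Let $(\bK,\ka)$ be an $\ell$-central pair with hull $\bG$. Then $\pm\RKG(\ka)$
 is a sum of $|N_{\bG^F}(\bK,\ka):\bK^F|$ distinct irreducible characters, all
 satisfying {\rm(QC)}. They are exactly the $\ell'$-characters of one block $c$.
 This block is $e$-cuspidal with defect group $\Zc(\bK)^F_\ell$, and it
 determines $(\bK,\ka)$ up to $\bG^F$-conjugacy. Every character satisfying
 {\rm(QC)} arises from such a pair.
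\end{prop}

\begin{proof}
Let $\tilde\ka\in\cE(\tbK^F,\tilde s)$ be an $\ell'$-character above $\ka$. As
$C_{\tbG^*}(\tilde s)\le\tbK^*$ is connected,
$\tilde\chi:=\pm R_\tbK^\tbG(\tilde\ka)$ is irreducible. We have
$\tilde\ka(1)_\ell=|\tbK^F:Z(\tbK)^F|_\ell$. Comparing with \eqref{eq:deg} for
$\tbK$ gives $\Zc(\bC_{\tilde s})_E=\Zc(\tbK^*)_E$. So $\tilde\chi$ satisfies
(QC).

The block of $\tilde\ka$ has the central defect group $Z(\tbK)^F_\ell$, and
$\tilde\ka$ is its only $\ell'$-character. By (L1) the block $\tilde c$ of
$\tilde\chi$ has the same defect, and $\tilde\chi$ is its only
$\ell'$-character. So $\tilde c$ is $e$-cuspidal by Lemma~\ref{lem:cusp}. Since
$\tilde c_\tbK\ne0$ by Proposition~\ref{prop:trunc}(b), $Z(\tbK)^F_\ell$ is a
defect group of $\tilde c$.

Let $\chi_1,\ldots,\chi_m$ be the constituents of $\tilde\chi|_{\bG^F}$. They
satisfy (QC). Every block covered by $\tilde c$ is $e$-cuspidal, and its
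$\ell'$-characters are among the $\chi_j$. Such a block has defect group
$Z(\tbK)^F_\ell\cap\bG^F=Z(\bK)^F_\ell$, which equals $\Zc(\bK)^F_\ell$ by the
condition on $\ka(1)$.

Let $\ka=\ka_1,\ldots,\ka_a$ be the constituents of $\tilde\ka|_{\bK^F}$. Each
$\ka_i$ vanishes at elements whose $\ell$-part is outside $\Zc(\bK)$. If $\bK_0$
is a proper $E$-split Levi subgroup of $\bK$, the same holds for
$\sR_{\bK_0}^\bK(\ka_i)$, by \eqref{eq:dx}. This function is also invariant
under translation by $Z(\bK_0)^F_\ell$. So it is zero, by \eqref{eq:centre}.

Put $\psi_i:=\pm\RKG(\ka_i)$, with positive degree. The Mackey formula now
reduces to
$$\langle\psi_i,\psi_j\rangle=|\{w\in N_{\bG^F}(\bK)/\bK^F\mid\ka_i^w=\ka_j\}|.$$
By (L3), $\sum_i\psi_i=\sum_j\chi_j$. The group $\Gamma$ permutes both families
transitively. So
$$\langle\psi_i,\psi_i\rangle\le\Big\langle\psi_i,\sum_j\psi_j\Big\rangle
  =\Big\langle\psi_i,\sum_j\chi_j\Big\rangle=m/a.$$
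The multiplicities of the $\chi_j$ in $\psi_i$ are integers with sum $m/a$, so
equality holds. Hence each $\psi_i$ is a sum of $m/a$ distinct $\chi_j$, and the
$\psi_i$ are pairwise orthogonal. In particular, the $\ka_i$ are pairwise
non-conjugate under $N_{\bG^F}(\bK)$.

Let $c$ be the block with $\ka\in\Irr(c_\bK)$. By
Proposition~\ref{prop:trunc}(b) it contains a constituent of $\psi_1$. The
stabiliser of $\ka$ in $\Gamma$ fixes $c$ and is transitive on these
constituents, so $c$ contains them all. The same applies to any $\ell$-central
pair $(\bK',\ka')$ with hull $\bG$.

Suppose that $(\bK',\ka')$ also yields $c$. By Proposition~\ref{prop:conjE} we
may conjugate so that $\bK'=\bK$ and $\ka'$ lies in the block of $\ka$. Then
$\ka'=\ka$, since that block has only one $\ell'$-character. This proves
uniqueness. Applied to $(\bK,\ka_i)$ with $i\ne1$, it shows that $c$ contains no
constituent of $\psi_i$.

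Finally, let $\chi\in\cE(\bG^F,s)$ satisfy (QC). Let $\bK$ be dual to
$C_{\bG^*}(\Zc(\bC_s)_E)$, which contains $\bC_s$. By (L1), an $\ell'$-character
$\tilde\chi$ above $\chi$ equals $\pm R_\tbK^\tbG(\tilde\ka)$ for some
$\tilde\ka$. By (QC), the constituents $\ka_i$ of $\tilde\ka|_{\bK^F}$ give
$\ell$-central pairs with hull $\bG$. One of the $\psi_i$ contains $\chi$.
\end{proof}

We now quote \cite[Thm.~A]{KM15} for simple simply connected $\bG$. Every block
is $\Xi(\bL,\la)$ for an $e$-Jordan quasi-central cuspidal pair $(\bL,\la)$. For
odd $\ell$ this pair is unique up to conjugacy. Under the hypotheses of
Theorem~A(e), it is unique even among the $e$-Jordan-cuspidal pairs with
$\la\in\cE(\bL^F,\ell')$.

\begin{prop}   \label{prop:exist}
 Every $e$-cuspidal block $c$ of $\bG^F$ contains a character satisfying
 {\rm(QC)}. If $\ell$ is odd, or $\cZ(\bG)$ is an $\ell$-group, then $c$
 contains only one $\ell'$-character.
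\end{prop}

\begin{proof}
Suppose first that $\bG$ is simple and simply connected. If $c=\Xi(\bL,\la)$,
then $\bL=\bG$ because $c$ is $e$-cuspidal. So $c$ contains a character
satisfying (QC), and only one if $\ell$ is odd. By
Proposition~\ref{prop:central}, all its $\ell'$-characters satisfy (QC).

Next let $\bG$ be a product of $m$ such groups $\bG_1$, permuted cyclically by
$F$. Projection identifies $\bG^F$ with $\bG_1^{F^m}$. It maps the $e$-tori of
$\bG$ onto the $e_\ell(q^m)$-tori of $(\bG_1,F^m)$, so all our notions
correspond. Taking direct products, we obtain existence, and uniqueness for odd
$\ell$, for all semisimple simply connected groups.

In general, by Lemma~\ref{lem:transfer} and \cite[1.7.13]{GM20}, we may assume
that $\bG_0:=[\bG,\bG]$ is simply connected. Then $c$ covers an $e$-cuspidal
block $c_0$ of $\bG_0^F$, and existence follows from Lemma~\ref{lem:transfer}.

By the proof of Proposition~\ref{prop:central}, the $\ell'$-characters of $c$
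all lie under one $\tilde\chi\in\Irr(\tbG^F)$. If $\cZ(\bG)$ is an $\ell$-group,
they coincide by Lemma~\ref{lem:stable}. If $\ell$ is odd, they all lie above
the unique $\ell'$-character of $c_0$. They then coincide because
$\tilde\chi|_{\bG_0^F}$ is multiplicity free.
\end{proof}

\subsection{Proof of Theorem A}
(a) Let $b$ be the block above $(\bL,c)$. By Theorem~\ref{thm:B} and adjunction
it contains the constituents of all $\RLG(\la)$ with $\la\in\Irr(c)$. These
virtual characters are non-zero, so $b$ is unique.

(b) The bijection follows from Theorem~\ref{thm:conj} and
Lemma~\ref{lem:cusp}. Let $D\le N:=N_{\bG^F}(\bL,c)$ be a maximal
$\ell$-subgroup with $\Br_D(c)\ne0$. Since $c\le b_\bL$, we have
$\Br_D(b)\ne0$. By Lemma~\ref{lem:delta}, $|N:D|_\ell=\delta(c)$, so
$|\bG^F:D|_\ell=\delta(b)$ by Theorem~\ref{thm:conj}. Thus $D$ is a defect group
of $b$.

The group $D\cap\bL^F$ lies in a defect group of $c$, and
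$$|N:\bL^FD|_\ell\,|\bL^F:D\cap\bL^F|_\ell=|N:D|_\ell=\delta(c).$$
So the first factor is $1$ and the second is $\delta(c)$, as claimed.

(c) Let $\bL$ be $e$-split. The $\ell$-central pairs of $\bG$ with hull $\bL$
are the $\ell$-central pairs of $\bL$ with hull $\bL$. By
Propositions~\ref{prop:central} and~\ref{prop:exist}, their $\bL^F$-classes
correspond bijectively to the $e$-cuspidal blocks of $\bL^F$. Since
$\RKG=\RLG\circ R_\bK^\bL$, the claim follows from (a) and (b).

(d) By the same two propositions, $(\bL,\la)$ is an $e$-Jordan quasi-central
cuspidal pair exactly when $\la$ is an $\ell'$-character in an $e$-cuspidal block
$c$ of $\bL^F$. In that case $\Xi(\bL,\la)=\RLG(c)$. So (b) and
Proposition~\ref{prop:central} give surjectivity and the fibres. As $\cZ(\bL)$
is a quotient of $\cZ(\bG)$, Proposition~\ref{prop:exist} gives bijectivity in
the stated cases.

(e) For simple simply connected groups, the quoted theorem shows that every
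$e$-Jordan-cuspidal pair $(\bL,\la)$ with $\la\in\cE(\bL^F,\ell')$ is
quasi-central. This carries over to $\bG$ by the reductions in the proof of
Proposition~\ref{prop:exist}, with Lemma~\ref{lem:transfer} applied to $\bL$.
Now use (d).\qed

\begin{exmp}
The following counterexample to injectivity of $\Xi$ is \cite[Ex.~3.16]{KM15}.
Let $\bG^F=\SL_r(q)$ with $r>1$ odd, $q\equiv1\pmod r$ and $q\equiv3\pmod4$, and
let $\ell=2$, so $e=2$. Let $s$ be the image in $\bG^*$ of the diagonal matrix
whose entries are the $r$-th roots of unity. The $r$ characters in
$\cE(\bG^F,s)$ satisfy (QC) and lie in one $2$-block.

In Theorem~A(c) this block has the single label $(\bT,\hat s)$, with $\bT$ the
diagonal torus, which is $E$-split with hull $\bG$. The $r$ characters are the
constituents of $R_\bT^\bG(\hat s)$, and $|N_{\bG^F}(\bT,\hat s):\bT^F|=r$, as in
Proposition~\ref{prop:central}.
\end{exmp}

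\begin{thebibliography}{99}

\bibitem{B05}
{\sc C. Bonnaf\'e}, Quasi-isolated elements in reductive groups.
Comm. Algebra {\bf33} (2005), 2315--2337.

\bibitem{B06}
{\sc C. Bonnaf\'e}, \emph{Sur les caract\`eres des groupes r\'eductifs finis \`a
centre non connexe}. Ast\'erisque {\bf306} (2006).

\bibitem{BM11}
{\sc C. Bonnaf\'e, J. Michel}, Computational proof of the Mackey formula for
$q>2$. J. Algebra {\bf327} (2011), 506--526.

\bibitem{BR03}
{\sc C. Bonnaf\'e, R. Rouquier}, Cat\'egories d\'eriv\'ees et vari\'et\'es de
Deligne--Lusztig. Publ. Math. Inst. Hautes \'Etudes Sci. {\bf97} (2003), 1--59.

\bibitem{BMM}
{\sc M. Brou\'e, G. Malle, J. Michel}, Generic blocks of finite reductive
groups. Ast\'erisque {\bf212} (1993), 7--92.

\bibitem{BrMi}
{\sc M. Brou\'e, J. Michel}, Blocs et s\'eries de Lusztig dans un groupe
r\'eductif fini. J. reine angew. Math. {\bf395} (1989), 56--67.

\bibitem{BP}
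{\sc M. Brou\'e, L. Puig}, Characters and local structure in $G$-algebras.
J. Algebra {\bf63} (1980), 306--317.

\bibitem{CE94}
{\sc M. Cabanes, M. Enguehard}, On unipotent blocks and their ordinary
characters. Invent. Math. {\bf117} (1994), 149--164.

\bibitem{CE99}
{\sc M. Cabanes, M. Enguehard}, On blocks of finite reductive groups and twisted
induction. Adv. Math. {\bf145} (1999), 189--229.

\bibitem{CE04}
{\sc M. Cabanes, M. Enguehard}, \emph{Representation Theory of Finite Reductive
Groups}. Cambridge University Press, 2004.

\bibitem{Co}
{\sc S. Cotner}, Base change and the Mackey formula in Deligne--Lusztig theory.
Preprint (2026), arXiv:2609.22331.

\bibitem{DM91}
{\sc F. Digne, J. Michel}, \emph{Representations of Finite Groups of Lie Type}.
Cambridge University Press, 1991.

\bibitem{En00}
{\sc M. Enguehard}, Sur les $l$-blocs unipotents des groupes r\'eductifs finis
quand $l$ est mauvais. J. Algebra {\bf230} (2000), 334--377.

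\bibitem{FLZ}
{\sc Z. Feng, C. Li, J. Zhang}, On the inductive blockwise Alperin weight
condition for type $\mathsf A$. arXiv:2008.06206.

\bibitem{GM20}
{\sc M. Geck, G. Malle}, \emph{The Character Theory of Finite Groups of Lie
Type: A Guided Tour}. Cambridge University Press, 2020.

\bibitem{KM13}
{\sc R. Kessar, G. Malle}, Quasi-isolated blocks and Brauer's height zero
conjecture. Ann. of Math. {\bf178} (2013), 321--384.

\bibitem{KM15}
{\sc R. Kessar, G. Malle}, Lusztig induction and $\ell$-blocks of finite
reductive groups. Pacific J. Math. {\bf279} (2015), 269--298. Numbering as in
arXiv:1506.02469.

\bibitem{KM23}
{\sc R. Kessar, G. Malle}, Jordan correspondence and block distribution of
characters. arXiv:2311.13510.

\bibitem{Na}
{\sc G. Navarro}, \emph{Characters and Blocks of Finite Groups}. Cambridge
University Press, 1998.

\bibitem{Ro24}
{\sc D. Rossi}, Counting conjectures and $e$-local structures in finite
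reductive groups. Adv. Math. {\bf436} (2024); arXiv:2204.00428.

\bibitem{Ro23}
{\sc D. Rossi}, The simplicial complex of Brauer pairs of a finite reductive
group. arXiv:2307.05250.

\bibitem{St}
{\sc R. Steinberg}, \emph{Endomorphisms of Linear Algebraic Groups}.
Mem. Amer. Math. Soc. {\bf80} (1968).

\end{thebibliography}
\end{document}
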